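\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Imag}{\operatorname{Im}}

\title{Saturation of Semiclassical $L^{q}$ Estimates and the Stability of Closed Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $P(h)$ be a self-adjoint semiclassical operator with curved characteristic set on a closed $n$-manifold. We determine when the $L^q$ estimates of Sogge and Koch--Tataru--Zworski are attained by $o(h)$ quasimodes, for every $q$ up to and including the critical exponent $q_c=2(n+1)/(n-1)$. For $2<q<q_c$ they are attained if and only if the classical flow has a linearly stable closed orbit. At $q_c$ they are attained if and only if the $L^\infty$ estimate is attained or some closed orbit is stable or \emph{refocusing}. The last mechanism affects the critical exponent alone. We also characterise saturation of the subcritical restriction estimates of Burq--G\'erard--Tzvetkov and Tacy on totally geodesic hypersurfaces. All the necessary conditions apply to exact eigenfunctions.
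\end{abstract}

Let $P=P(h)$ be a self-adjoint semiclassical pseudodifferential operator on a closed manifold $M$ of dimension $n\geq2$, subject to the conditions of Definition \ref{admissible}. Localised, $L^2$ normalised solutions of $Pu=O_{L^2}(h)$ satisfy $\norm{u}_{L^q}\lesssim h^{-\delta(q)}$, where
$$\delta(q)=\begin{cases}\frac{n-1}{2}\left(\frac12-\frac1q\right),&2\leq q\leq q_c,\\[2pt]
\frac{n-1}{2}-\frac nq,&q_c\leq q\leq\infty,\end{cases}\qquad q_c=\frac{2(n+1)}{n-1}.$$
This is due to Sogge \cite{sogge} for the Laplacian and to Koch, Tataru and Zworski \cite{ktz} in general. Burq, G\'erard and Tzvetkov \cite{bgt} and Tacy \cite{tacy} proved the corresponding estimates on submanifolds. An $O(h)$ quasimode may be cut off to a small region of phase space, so these estimates cannot detect the global behaviour of the classical flow.

Eigenfunctions solve the equation with an error $o(h)$, and this smaller error does not survive such a cutoff. One would like to know which flows allow a quasimode with error $o(h)$ to be as large as the estimates permit. Theorem \ref{main} answers this for $2<q<q_c$, and at $q_c$ it identifies every mechanism other than maximal $L^\infty$ growth. No assumption is made on curvature, conjugate points, analyticity or non-degeneracy of closed orbits. Theorem \ref{restriction} gives the subcritical answer on totally geodesic hypersurfaces.

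The principal example is $P=h^2\Delta_g-1$, with $\Delta_g$ the positive Laplacian. There the question is whether
$$\Lambda(q)=\lim_{\varepsilon\to0}\limsup_{\lambda\to\infty}\lambda^{-\delta(q)}\norm{\mathbf 1_{[\lambda,\lambda+\varepsilon]}(\sqrt{\Delta_g})}_{L^2\to L^q}$$
is positive. When $\Lambda(q)=0$, all normalised eigenfunctions are $o(\lambda^{\delta(q)})$ in $L^q$. We show that for $2<q<q_c$ one has $\Lambda(q)>0$ exactly when some closed geodesic has only bounded normal Jacobi fields. We also find an analytic torus on which $\Lambda(q_c)>0$ although $\Lambda(q)=0$ for every other $q>2$. Thus improvements on both sides of the critical exponent need not give an improvement at it.

For $q>q_c$ the problem has been studied by Sogge and Zelditch \cite{sz02,sz16}, Sogge, Toth and Zelditch \cite{stz}, Galkowski \cite{galkowski}, and Canzani and Galkowski \cite{cg}. For analytic metrics \cite{sz16} gives a complete answer: $\Lambda(\infty)>0$ if and only if there is a self-focal point whose first return map preserves a non-zero finite absolutely continuous measure. Together with Theorem \ref{main} this settles every exponent for analytic metrics. For $q<q_c$, Bourgain \cite{bourgain}, Sogge \cite{soggekn}, and Blair and Sogge \cite{bs17} showed that saturation forces concentration in geodesic tubes. Sogge \cite{soggekn} also showed that on a surface the $L^2$ restriction bound improves on any arc that is not part of a closed geodesic. Blair \cite{blair} has recently developed a phase space approach to non-concentration in these tube norms. Paul and Uribe \cite{pu} related the spectral measure of a fixed coherent state to the stability of the orbit through it. Our treatment of $q<q_c$ is close in spirit to these works, and sufficiency in that range is essentially the Gaussian beam construction of Ralston \cite{ralston}. At $q_c$, improvements have been obtained under curvature hypotheses by Sogge \cite{soggecrit}, Blair and Sogge \cite{bs19}, and Huang and Sogge \cite{hs}. These come with logarithmic rates, which we do not pursue. We know of no earlier necessary and sufficient dynamical condition for $q\leq q_c$.

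Section \ref{semiclassical} collects the definitions and states the results.

\section{Semiclassical Analysis}\label{semiclassical}

Put $d=n-1$ and fix a smooth density on $M$. The parameter $h$ runs through a sequence tending to zero, and we pass to subsequences freely. Unlabelled norms are $L^2$ norms or operator norms on $L^2$. We use the standard calculus, Egorov's theorem and defect measures as in \cite{zworski}, with a quantisation $\Op$ that is self-adjoint on real symbols. We assume that $P$ is formally self-adjoint, that its full symbol is smooth in $h$, and that $\Sigma=\{p=0\}$ is compact, where $p$ is the principal symbol.

\begin{defin}
A family $u$ is localised if $u=\Op(\chi)u+O_{C^\infty}(h^\infty)$ for some $\chi\in C_c^\infty(T^*M)$. A bounded localised family concentrates on a compact set $\Gamma\subset T^*M$ if all its defect measures are supported in $\Gamma$.
\end{defin}

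If $u$ concentrates on $\Gamma$, and $f\in C_c^\infty$ equals the constant $\beta$ on $\Gamma$, then $\norm{\Op(f)u-\beta u}\to0$. Localised families obey the Sobolev estimate
\begin{equation}\label{sobolev}
\norm{u}_{L^{q_2}}\lesssim h^{n(1/q_2-1/q_1)}\norm{u}_{L^{q_1}}+O(h^\infty),\qquad q_1\leq q_2.
\end{equation}

\begin{defin}\label{admissible}
The symbol $p$ is admissible if
\begin{itemize}
\item[(A1)] $\partial_\xi p\neq0$ on $\Sigma$;
\item[(A2)] each hypersurface $\Sigma\cap T_x^*M\subset T^*_xM$ has definite second fundamental form.
\end{itemize}
\end{defin}

These are the hypotheses of \cite{tacy}, and we impose them throughout.

\begin{thm}[\cite{ktz,tacy}]\label{known}
Let $u$ be localised. Then for $2\leq q\leq\infty$,
$$\norm{u}_{L^q(M)}\lesssim h^{-\delta(q)}\left(\norm{u}+h^{-1}\norm{Pu}\right)+O(h^\infty).$$
If $Y$ is a compact smooth hypersurface and $2\leq q\leq\frac{2n}{n-1}$, the same estimate holds for $\norm{u}_{L^q(Y)}$, with $\delta(q)$ replaced by $\delta_Y(q)=\frac d4-\frac{d-1}{2q}$.
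\end{thm}

\begin{defin}
A narrow quasimode is a localised family with $\norm{u}=1$ and $\norm{(P-h\nu)u}=o(h)$ for some bounded real $\nu=\nu(h)$. The exponent $q$ is attained if some narrow quasimode satisfies $\norm{u}_{L^q(M)}\gtrsim h^{-\delta(q)}$. It is attained on $Y$ if some narrow quasimode satisfies $\norm{u}_{L^q(Y)}\gtrsim h^{-\delta_Y(q)}$.
\end{defin}

Let $\Phi_t$ be the flow of the Hamilton vector field $H_p$, and let $\pi:T^*M\to M$ be the projection. For $\rho\in\Sigma$ the space
$$N_\rho=T_\rho\Sigma/\R H_p$$
is symplectic of dimension $2d$. By (A1), the image $V_\rho$ of $T_\rho\Sigma\cap\ker d\pi$ in $N_\rho$ is Lagrangian. If $\Phi_T(\rho)=\rho$, then $d\Phi_T$ induces the linear Poincar\'e map $\cP_{\rho,T}$ on $N_\rho$. We call an invertible linear map \emph{power bounded} if its positive and negative powers are uniformly bounded.

\begin{defin}
A closed orbit $\gamma\subset\Sigma$ is stable if its linear Poincar\'e map is power bounded. It is refocusing if, for some $\rho\in\gamma$ and some period $T>0$, not necessarily minimal, $\cP_{\rho,T}$ preserves $V_\rho$ and its restriction to $V_\rho$ is power bounded.
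\end{defin}

For the Laplacian, $N_\rho$ is the space of normal Jacobi fields, and $V_\rho$ consists of those vanishing at time zero. A closed geodesic is stable if all normal Jacobi fields are bounded on $\R$. It is refocusing if, for some choice of starting point, those that vanish at time zero are bounded on $\R$ and all vanish again after some number of circuits.

\begin{thm}\label{main}
Let $P$ be as above, with admissible symbol.
\begin{itemize}
\item[(i)] An exponent $2<q<q_c$ is attained if and only if $\Sigma$ contains a stable closed orbit.
\item[(ii)] The exponent $q_c$ is attained if and only if $q=\infty$ is attained, or $\Sigma$ contains a closed orbit that is stable or refocusing.
\item[(iii)] An exponent $q>q_c$ is attained if and only if $q=\infty$ is attained.
\end{itemize}
Moreover, a narrow quasimode that saturates the estimate in (i) has a defect measure giving positive mass to a stable closed orbit. One that saturates the estimate in (ii) either saturates the $L^\infty$ estimate along a subsequence, or has a defect measure giving positive mass to a stable or refocusing closed orbit.
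\end{thm}

Part (iii) is elementary and well known, and is included for completeness.

\begin{thm}\label{restriction}
Let $P=h^2\Delta_g-1$. Let $Y$ be a closed embedded totally geodesic hypersurface or, if $n=2$, a compact embedded geodesic arc. Let $2<q<\frac{2n}{n-1}$, where $q=2$ is also allowed if $n=2$. Then $q$ is attained on $Y$ if and only if some stable closed geodesic of $M$ has an arc in $Y$.
\end{thm}

\begin{cor}\label{laplace}
For $P=h^2\Delta_g-1$, the exponent $q$ is attained if and only if $\Lambda(q)>0$. Furthermore:
\begin{itemize}
\item[(a)] On a surface, $\Lambda(6)>0$ if and only if $\Lambda(\infty)>0$ or there is a closed geodesic that is not hyperbolic and has conjugate points.
\item[(b)] There is a real analytic metric on the two-torus for which $\Lambda(6)>0$ and $\Lambda(q)=0$ for all $q\in(2,\infty]\setminus\{6\}$.
\end{itemize}
\end{cor}

\begin{remark}
The sufficiency statements produce quasimodes, and we do not claim that exact eigenfunctions saturate the estimates. For $q\leq\frac{2n}{n-1}$ on hypersurfaces, the endpoint and the case where $Y$ is not totally geodesic are not treated here.
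\end{remark}

The proof of necessity starts from a level set. Saturation will give an angle $\theta=\theta(h)$ and sets $E_h\subset M$ such that
\begin{equation}\label{level}
h^{1/2}\lesssim\theta\to0,\qquad |u|\gtrsim(\theta/h)^{d/2}\ \text{ on }E_h,\qquad |E_h|\gtrsim h^n\theta^{-d-2}.
\end{equation}
These are the height and volume of the focal region of a pencil of rays of aperture $\theta$. We show that $u$ correlates with such a pencil. As $u$ is narrow, it also correlates with the images of the pencil under the propagator, so the pencil must overlap itself after arbitrarily long times. An uncertainty principle turns this overlap into bounds on the Poincar\'e map. The case $\theta\approx h^{1/2}$ gives stability, and the case $\theta\gg h^{1/2}$ gives refocusing.

Section \ref{factorisation} reduces \eqref{level} to a statement about one oscillatory integral operator. Section \ref{inverse} proves an inverse theorem for that operator, and Section \ref{recurrence} deduces the conditions on the flow. Section \ref{beams} constructs the quasimodes. The proofs are assembled in Section \ref{completion}.

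\section{Symbol Factorisation}\label{factorisation}

In this section $u$ is localised, $\norm u=1$ and $\norm{Pu}\lesssim h$. We use the reduction of \cite{ktz,tacy}. Up to $O(h^\infty)$, write $u$ as a finite sum of terms $\Op(\chi)u$, where each $\chi$ is either supported away from $\Sigma$ or supported in a small neighbourhood of a point of $\Sigma$. A term of the first kind is $O(h)$ in $L^2$. By \eqref{sobolev} and interpolation, it is therefore
\begin{equation}\label{elliptic}
O(h^{1/2-1/q_c})\quad\text{in the Lorentz space }L^{q_c,2}.
\end{equation}

Let $w=\Op(\chi)u$ be a term of the second kind. Choose coordinates $x=(t,x')\in\R\times\R^d$, centred at the base point, in which the density is $dx$ and
$$p=e(x,\xi)\big(\xi_1-a(x,\xi')\big),\qquad e\neq0,$$
near the support of $\chi$. By (A2), $\partial^2_{\xi'}a$ is definite there. Extend $a$ to a real function in $C_c^\infty$. We may take $w$ to be supported in the chart, with $t$ in a short interval $J$, and then $(hD_t-a^w)w=O_{L^2}(h)$.

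Let $U(t)$ be the unitary solution of $hD_tU=a^w(t,x',hD_{x'})U$ with $U(0)=I$. Put $g(t)=U(t)^*w(t)$, and let $G(t)$ be the unitary semiclassical Fourier transform of $g(t)$. Then $G$ is supported in $J$ and
\begin{equation}\label{H1}
\norm{\partial_tG}_{L^2(J\times\R^d)}\lesssim1,\qquad \sup_t\norm{G(t)}\lesssim1.
\end{equation}
By Egorov's theorem, $g(t)$ is microlocalised in a small set. The usual parametrix \cite[Chapter 10]{zworski} therefore gives
\begin{equation}\label{parametrix}
w(x)=h^{-d/2}[\cT G(t)](x)+O(h^\infty),\qquad \cT F(x)=\int e^{\frac ih\phi(x,\eta)}b(x,\eta)F(\eta)\,d\eta.
\end{equation}
The amplitude $b$ has small compact support and is bounded in $C^\infty$. The phase satisfies $\phi(0,x',\eta)=x'\cdot\eta$, and on a fixed product neighbourhood of the support of $b$,
\begin{equation}\label{phase}
\partial_t\phi=a(x,\partial_{x'}\phi),\qquad\norm{\partial^2_{x'\eta}\phi-I}\leq\tfrac12,\qquad\partial^2_{\xi'}a(x,\partial_{x'}\phi)\text{ is definite}.
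\end{equation}
The flow $\kappa_t$ of $\xi_1-a$ on $T^*\R^d$ maps $(\partial_\eta\phi(x,\eta),\eta)$ to $(x',\partial_{x'}\phi(x,\eta))$. Its trajectories lift to reparametrised orbits of $H_p$ in $\Sigma$.

We need two known estimates for operators whose phase satisfies \eqref{phase}. The first is the stationary phase bound (see \cite[Section 4]{tacy})
\begin{equation}\label{kernel}
|\cT\cT^*(x,\tilde x)|\lesssim\left(1+|x-\tilde x|/h\right)^{-d/2}.
\end{equation}
The second is the Lorentz form of Stein's oscillatory integral theorem, due to Bak and Seeger \cite{bak}:
\begin{equation}\label{lorentzT}
\norm{\cT F}_{L^{q_c}}\lesssim\norm{\cT F}_{L^{q_c,2}}\lesssim h^{n/q_c}\norm F.
\end{equation}
We will often use the identities $dq_c/2=d+2$ and $d/2-n/q_c=1/q_c$.

\begin{lem}\label{lorentz}
We have $\norm{u}_{L^{q_c,2}}\lesssim h^{-1/q_c}$.
\end{lem}

\begin{proof}
Since $|\cT G(t)(x)|\leq\int_J|\cT\partial_sG(s)(x)|\,ds$, this follows from Minkowski's inequality together with \eqref{elliptic}, \eqref{H1}, \eqref{parametrix} and \eqref{lorentzT}.
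\end{proof}

\begin{lem}\label{freeze}
Suppose that \eqref{level} holds. Then along a subsequence there are a cutoff $\chi$ of the second kind, a fixed time $s_0$ and sets $E'\subset E_h$ such that
$$|E'|\gtrsim h^n\theta^{-d-2},\qquad|\cT G(s_0)|\gtrsim\theta^{d/2}\ \text{ on }E'.$$
\end{lem}

\begin{proof}
By \eqref{elliptic} and Chebyshev's inequality, the terms of the first kind are comparable to $(\theta/h)^{d/2}$ only on a set of measure $o(h^n\theta^{-d-2})$. So for one $\chi$ of the second kind, $|\cT G(t)(x)|\geq c\theta^{d/2}$ on a subset of $E_h$ of measure at least $ch^n\theta^{-d-2}$.

Divide $J$ into intervals $I$ of length at most $\sigma$, with left endpoints $s_I$. By \eqref{lorentzT},
$$\sum_I\norm{\cT G(t)-\cT G(s_I)}^{q_c}_{L^{q_c}(I\times\R^d)}\lesssim h^n\sum_I\Big(\int_I\norm{\partial_sG}ds\Big)^{q_c}\lesssim h^n\sigma^{q_c/2}.$$
The difference therefore exceeds $c\theta^{d/2}/2$ on a set of measure $O(\sigma^{q_c/2}h^n\theta^{-d-2})$. Fix $\sigma$ small, and choose one of the finitely many intervals.
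\end{proof}

\section{Inverse Strichartz estimates}\label{inverse}

We now show that the level set of Lemma \ref{freeze} is produced by frequency cubes of size $\theta$. The passage from bilinear to refined linear estimates goes back to \cite{tvv,bv}, and variable coefficient versions appear in \cite{bs17,jao}. Our input is the following case of Lee's bilinear theorem. Put $r=\frac{d+3}{d+1}$.

\begin{thm}[{\cite[Theorem 1.1]{lee}}]\label{leethm}
Let $\Omega(t,y,\zeta)$ range over a bounded set of smooth real functions on a fixed product of balls, with $\partial_t\partial_\zeta^2\Omega$ uniformly definite. Let $b_1,b_2$ range over a bounded subset of $C_c^\infty$ of that product, with $\zeta$-supports at distance at least $1/2$. Put
$$T_iG(t,Y)=\int e^{i\mu(Y\cdot\zeta+\Omega(t,\vartheta Y,\zeta))}b_i(t,Y,\zeta)G(\zeta)\,d\zeta.$$
There is $\vartheta_*>0$ such that, for $0<\vartheta\leq\vartheta_*$, $\mu\geq1$ and $\varepsilon>0$,
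$$\norm{T_1G_1\,T_2G_2}_{L^r}\leq C_\varepsilon\mu^{-n/r+\varepsilon}\norm{G_1}\norm{G_2}.$$
\end{thm}

Here the mixed Hessian in $(Y,\zeta)$ is $I+O(\vartheta)$, and the curvature matrix is $\partial_t\partial^2_\zeta\Omega+O(\vartheta)$, which is definite. Lee's non-degeneracy and transversality conditions thus hold uniformly. The constant is uniform over such families, as in the rescaling arguments of \cite{lee,bs17}.

Fix $x_1$ in the spatial support of $b$ and a small $\tau>0$. Write
$$\cT^\tau F(X)=\cT F(x_1+\tau X),\qquad R=\tau/h,$$
for $X$ in the unit cube $\cC_0$ centred at the origin. For a set $S\subset\R^d$ put $F_S=\mathbf 1_SF$. Two dyadic cubes of the same size are \emph{adjacent} if their closures meet. We write $S\sim S'$ if they are not adjacent but their parents are.

\begin{lem}\label{bilinear}
Let $S\sim S'$ have side $\vartheta$, where $R^{-1/2}\leq\vartheta\leq\vartheta_*$ and $\vartheta_*$ is a small constant. Then, uniformly in $x_1$ and $\tau$,
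$$\norm{\cT^\tau F_S\,\cT^\tau F_{S'}}_{L^r(\cC_0)}\lesssim R^{-\frac d2(1+\frac1r)}(R\vartheta^2)^{-\frac1{2(d+3)}}\norm{F_S}\norm{F_{S'}}.$$
\end{lem}

\begin{proof}
After multiplying $F$ by a unimodular function, we may regard $\cT^\tau$ as having the phase $R\phi^\tau$, where
$$\phi^\tau(X,\eta)=\tau^{-1}\big(\phi(x_1+\tau X,\eta)-\phi(x_1,\eta)\big).$$
These functions are bounded in $C^\infty$ and satisfy \eqref{phase} uniformly, with $a(x_1+\tau X,\cdot)$ in place of $a$. We drop the superscript and write $X=(t,x')$.

Let $\eta_0$ be the centre of $S$, and use $t$ and $y=\partial_\eta\phi(X,\eta_0)$ as coordinates. Taylor's theorem gives
$$\phi(X,\eta_0+\vartheta\zeta)=\phi(X,\eta_0)+\vartheta y\cdot\zeta+\vartheta^2\Omega(t,y,\zeta),$$
with $\Omega$ bounded in $C^\infty$ for bounded $\zeta$. Differentiating the eikonal equation once in $\eta$ shows that the derivative in $t$ at fixed $y$ is $\partial_t-\partial_{\xi'}a\cdot\partial_{x'}$. Differentiating it twice gives
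$$\partial_t\partial_\zeta^2\Omega=(\partial^2_{x'\eta}\phi)^{T}(\partial^2_{\xi'}a)(\partial^2_{x'\eta}\phi)+O(\vartheta),$$
which is definite.

Set $y=\vartheta Y$ and $\mu=R\vartheta^2$. Set also $G_1(\zeta)=F_S(\eta_0+\vartheta\zeta)$ and $G_2(\zeta)=F_{S'}(\eta_0+\vartheta\zeta)$. Insert into the amplitude smooth cutoffs in $\zeta$ that equal one on the rescaled cubes and have separated supports. Then $|\cT^\tau F_S|=\vartheta^d|T_1G_1|$ and $|\cT^\tau F_{S'}|=\vartheta^d|T_2G_2|$, where the $T_i$ are as in Theorem \ref{leethm}, except that $Y$ ranges over a large set.

To deal with this, write $G_i=\sum_{k\in\Z^d}G_{i,k}$ orthogonally, where $G_{i,k}$ is a superposition of the functions $e^{-i\mu W\cdot\zeta}$ with $W\in k+[0,1)^d$. Let $Y\in j+[0,1)^d$. If $|j-k|$ exceeds a fixed constant, integration by parts in $\zeta$ gives
$$|T_iG_{i,k}|\lesssim_N(\mu|j-k|)^{-N}\norm{G_{i,k}}.$$
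For all $k$ we have the trivial bound $|T_iG_{i,k}|\lesssim\norm{G_{i,k}}$. When both indices are close to $j$, we translate in $Y$ and apply Theorem \ref{leethm}. The $L^r$ norm of $T_1G_1T_2G_2$ over the $j$th cube is therefore at most
$$C\mu^{-n/r+\varepsilon}c_{1,j}c_{2,j},\qquad c_{i,j}=\sum_k(1+|j-k|)^{-d-1}\norm{G_{i,k}}.$$
Since $r\geq1$ and $\sum_jc_{i,j}^2\lesssim\norm{G_i}^2$, these bounds can be summed over $j$.

Undoing the scaling gives the constant
$$\vartheta^{d+d/r}\mu^{-n/r+\varepsilon}=R^{-\frac d2(1+\frac1r)}\mu^{-\frac1{d+3}+\varepsilon}.$$
Take $\varepsilon=\frac1{2(d+3)}$.
\end{proof}

\begin{prop}\label{inverseprop}
Let $h^{1/2}\lesssim\theta\to0$ and $\norm F\lesssim1$. Suppose that $|\cT F|\gtrsim\theta^{d/2}$ on a set $E'$ with $|E'|\gtrsim h^n\theta^{-d-2}$. Then there are a dyadic number $\theta_1\approx\theta$ and a set $E''\subset E'$, with $|E''|\gtrsim h^n\theta^{-d-2}$, having the following property. For each $x\in E''$ there is a dyadic cube $Q_x$ of side $\theta_1$ such that
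$$|\cT F_{Q_x}(x)|\gtrsim\theta^{d/2}.$$
\end{prop}

\begin{proof}
Multiplying $\theta$ by a constant, we may assume that $\tau=h/\theta^2$ is small. Splitting $F$ into boundedly many pieces and shrinking $E'$, we may assume that $F$ is supported in one dyadic cube of side at most $\vartheta_*$ and of size comparable to $\vartheta_*$.

We first localise in space, by an argument of Bourgain \cite{bourgain91}. Choose $v$ with $|v|=\mathbf 1_{E'}$ and $\ip{\cT F}{v}=\int_{E'}|\cT F|$. Then $\theta^d|E'|^2\lesssim\norm{\cT^*v}^2$. Tile $\R^n$ by cubes $\cC$ of side $L\tau$, and expand $\norm{\cT^*v}^2$ as a sum over pairs of cubes. By \eqref{kernel}, the non-adjacent pairs contribute $O(L^{-d/2}\theta^d|E'|^2)$. This can be absorbed if $L$ is a large constant. The dual of \eqref{lorentzT} bounds the adjacent pairs, and we obtain
$$\theta^d|E'|^2\lesssim h^{\frac{nd}{d+2}}\sum_\cC|E'\cap\cC|^{1+\frac2{d+2}}\leq h^{\frac{nd}{d+2}}|E'|\max_\cC|E'\cap\cC|^{\frac2{d+2}}.$$
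Thus $|E'\cap\cC|\gtrsim h^n\theta^{-d-2}$ for some $\cC$. Subdividing, the same is true for a cube of side $\tau$ centred at a point $x_1$ of $E'$. Now $R=\theta^{-2}$. In the variable $X$ we have, for some $c>0$,
\begin{equation}\label{rescaled}
|\cT^\tau F|^2\geq cR^{-d/2}\quad\text{on a subset of $\cC_0$ of measure at least }cR^{-d/2}.
\end{equation}

Next we localise in frequency. Let $\theta_1=K\theta$ be dyadic, with $K$ comparable to a large constant chosen below. The letters $Q,Q'$ denote dyadic cubes of side $\theta_1$. Put
$$\mathcal M=\max_Q|\cT^\tau F_Q|,\qquad\cS^2=\sum_Q|\cT^\tau F_Q|^2,\qquad\cS_S^2=\sum_{Q\subset S}|\cT^\tau F_Q|^2.$$
Each non-adjacent pair $(Q,Q')$ lies in exactly one pair $S\sim S'$ of side at least $\theta_1$. Expanding $(\cT^\tau F)^2$ and $\cS^4$ accordingly gives
$$|\cT^\tau F|^2\lesssim\cS^2+\sum_{S\sim S'}|\cT^\tau F_S\,\cT^\tau F_{S'}|,\qquad\cS^4\lesssim\mathcal M^2\cS^2+\Big(\sum_{S\sim S'}\cS_S\cS_{S'}\Big)^2.$$
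It follows that
\begin{equation}\label{pointwise}
|\cT^\tau F|^2\lesssim\mathcal M^2+B,\qquad B=\sum_{S\sim S'}\left(|\cT^\tau F_S\,\cT^\tau F_{S'}|+\cS_S\cS_{S'}\right).
\end{equation}

By Khintchine's inequality, $\cS_S\cS_{S'}$ is bounded by a constant times the average of
$$\Big|\cT^\tau\sum_{Q\subset S}\pm F_Q\Big|\,\Big|\cT^\tau\sum_{Q'\subset S'}\pm F_{Q'}\Big|$$
over independent signs. So $\cS_S\cS_{S'}$ also obeys the estimate of Lemma \ref{bilinear}. At each scale, $\sum_{S\sim S'}\norm{F_S}\norm{F_{S'}}\lesssim\norm F^2$. Summing over the dyadic scales $\vartheta\geq KR^{-1/2}$ gives
$$\norm{B}_{L^r(\cC_0)}\lesssim K^{-\frac1{d+3}}R^{-\frac d2(1+\frac1r)}.$$
For any fixed $c'>0$, the set where $B>c'R^{-d/2}$ therefore has measure less than $\frac c2R^{-d/2}$ once $K$ is large. By \eqref{pointwise}, $\mathcal M^2\gtrsim R^{-d/2}=\theta^d$ on at least half of the set in \eqref{rescaled}. Returning to the variable $x$ proves the proposition.
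\end{proof}

\section{Propagation and Recurrence}\label{recurrence}

We begin with two facts about Hilbert spaces. The second is the uncertainty principle that we need.

\begin{lem}\label{bessel}
Let $v,v_1,\dots,v_N$ be unit vectors with $|\ip{v}{v_j}|\geq c$ for all $j$, where $N\geq2/c^2$. Then $|\ip{v_i}{v_j}|\geq c^2/2$ for some $i\neq j$.
\end{lem}

\begin{proof}
After adjusting phases, $N^2c^2\leq\|\sum v_j\|^2\leq N+N^2\max_{i\neq j}|\ip{v_i}{v_j}|$.
\end{proof}

\begin{lem}\label{uncertainty}
Let $A,B$ be bounded self-adjoint operators, and let $\Psi,\Psi'$ be unit vectors with $|\ip{\Psi}{\Psi'}|\geq c>0$. Suppose that $\beta\in\R$, $m'>0$ and
$$\norm{A\Psi}\leq m,\qquad\norm{B\Psi'}\leq m',$$
$$\norm{\tfrac ih[B,A]\Psi-\beta\Psi}\leq\varepsilon,\qquad\norm{[B,[B,A]]}\leq Kh^2.$$
Then $|\beta|\leq C_c\,(mm'/h+\varepsilon+Kh/m')$, where $C_c$ depends only on $c$.
\end{lem}

\begin{proof}
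Put $\Psi_s=e^{-isB/h}\Psi$. Taylor expansion of $e^{isB/h}Ae^{-isB/h}$ gives
$$\norm{(A-s\beta)\Psi_s}\leq m+|s|\varepsilon+Ks^2.$$
We also have $|\ip{\Psi_s}{\Psi'}|\geq c-|s|m'/h$. Let $N=\lceil8/c^2\rceil$ and $\sigma=ch/(2Nm')$. By Lemma \ref{bessel}, there are distinct $s,s'\in\{\sigma,2\sigma,\dots,N\sigma\}$ with $|\ip{\Psi_s}{\Psi_{s'}}|\geq c^2/8$. Since $A$ is self-adjoint,
$$(s-s')\beta\ip{\Psi_s}{\Psi_{s'}}=\ip{\Psi_s}{(A-s'\beta)\Psi_{s'}}-\ip{(A-s\beta)\Psi_s}{\Psi_{s'}}.$$
Hence $\sigma|\beta|c^2/8\leq2(m+N\sigma\varepsilon+KN^2\sigma^2)$, which is the claim.
\end{proof}

Define the widths
$$m_j=h/\theta\quad(1\leq j\leq d),\qquad m_j=\theta\quad(d<j\leq2d).$$
Under \eqref{level}, both $m_j$ and $h/m_j$ tend to zero.

\begin{lem}\label{tube}
Let $u$ be localised, with $\norm u=1$ and $\norm{Pu}\lesssim h$, and suppose that \eqref{level} holds. Then along a subsequence there are a point $\rho\in\Sigma$, a number $\ell>0$, localised unit vectors $\Psi$, and real symbols $f_1,\dots,f_{2d}$ depending on $h$ and converging in $C_c^\infty(T^*M)$ to $f_1^0,\dots,f_{2d}^0$, with the following properties.
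\begin{itemize}
\item[(a)] $|\ip u\Psi|\gtrsim1$, and $\Psi$ concentrates on $\Gamma=\Phi_{[-\ell,\ell]}(\rho)$.
\item[(b)] $\norm{\Op(f_j)\Psi}\lesssim m_j$ for each $j$.
\item[(c)] $H_pf^0_j=0$ on a neighbourhood in $\Sigma$ of $\Phi_{[-3\ell,3\ell]}(\rho)$, and the $df_j^0$ are symplectic coordinates on $N_\rho$. The Lagrangian subspace
$$W=\{df^0_1=\dots=df_d^0=0\}\subset N_\rho$$
is the image under the flow of $V_{\rho'}$, for some $\rho'$ on the orbit of $\rho$.
\item[(d)] Suppose that $\theta\approx h^{1/2}$, that $Y$ is a given closed set, and that $\sup_{E_h}\operatorname{dist}(\cdot,Y)\to0$. Then $\pi\Phi_s(\rho)\in Y$ for a set of $s$ of positive measure.
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma \ref{freeze}, and then Proposition \ref{inverseprop} with $F=G(s_0)$. For $x\in E''$ let $\eta_x$ be the centre of $Q_x$. Choose a real $\beta_0\in C_c^\infty(\R^d)$ close in $L^2$ to the indicator function of the unit cube centred at the origin. Define $\psi_x\in L^2(\R^d_z)$ by its semiclassical Fourier transform,
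$$\widehat\psi_x(\eta)=\theta^{-d/2}\beta_0\Big(\frac{\eta-\eta_x}{\theta_1}\Big)\overline{b(x,\eta)}\,e^{-\frac ih\phi(x,\eta)}.$$
Replacing the indicator function by $\beta_0$ changes $\cT F_{Q_x}(x)$ by an arbitrarily small multiple of $\theta^{d/2}$. So for a suitable fixed $\beta_0$,
$$|\ip{g(s_0)}{\psi_x}|\gtrsim1,\qquad\norm{\psi_x}\approx1.$$
Multiplication by $z$ acts as $ih\partial_\eta$ on the Fourier side. Hence
\begin{equation}\label{widths}
\norm{\big(z-\partial_\eta\phi(x,hD)\big)\psi_x}\lesssim h/\theta,\qquad\norm{(hD-\eta_x)\psi_x}\lesssim\theta.
\end{equation}
With $z_x=\partial_\eta\phi(x,\eta_x)$ it follows that $\norm{(z-z_x)\psi_x}\lesssim\theta$. The point $x$ lies on the ray, that is the projected trajectory of $\kappa_t$, with initial data $(z_x,\eta_x)$.

We now select a point $x_0\in E''$. Any choice will do, except in the situation of (d). In that situation the last estimates give
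$$|\ip{\psi_x}{\psi_{\tilde x}}|\lesssim h^{1/2}\,|(z_x,\eta_x)-(z_{\tilde x},\eta_{\tilde x})|^{-1}.$$
By Lemma \ref{bessel}, the points $(z_x,\eta_x)$ are covered by boundedly many balls of radius $O(h^{1/2})$. So we can choose $x_0$ such that a part of $E''$ of measure $\gtrsim h^{d/2}$ lies within $O(h^{1/2})$ of the ray with data $(z_{x_0},\eta_{x_0})$. That ray is then within $o(1)$ of $Y$ for a set of times of measure $\gtrsim1$. The upper limit of these sets of times has positive measure, so any limiting ray satisfies (d).

Pass to a subsequence along which $x_0$ and $\eta_{x_0}$ converge. Let $\rho\in\Sigma$ be the point with $t=s_0$ on the limiting trajectory. On $T^*\R^d$ consider the symplectic coordinates
$$y_j=z_j-\partial_{\eta_j}\phi(x_0,\eta),\qquad y_{d+j}=\eta_j-(\eta_{x_0})_j\qquad(1\leq j\leq d).$$
Multiply them by a fixed cutoff equal to one near the limit of $(z_{x_0},\eta_{x_0})$, and put $y_j(t)=y_j\circ\kappa_t^{-1}$. By \eqref{widths} and Egorov's theorem,
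$$\norm{y_j(t)^wU(t)\psi_{x_0}}\lesssim m_j+h\lesssim m_j.$$

Let $\omega\geq0$ be a smooth function of integral one, supported in a short interval about $s_0$, and put $\Psi_0(t)=\omega(t)U(t)\psi_{x_0}$. Then
$$\ip{w}{\Psi_0}=\int\omega(t)\ip{g(t)}{\psi_{x_0}}\,dt.$$
By \eqref{H1}, $\norm{g(t)-g(s_0)}\lesssim|t-s_0|^{1/2}$. So $|\ip w{\Psi_0}|\gtrsim1$ for any fixed $\omega$ of sufficiently small support.

Let $\Psi$ be the normalisation of $\Op(\chi)^*\Psi_0$. The family $\psi_{x_0}$ concentrates at a point, and $(hD_t-a^w)\Psi_0=O(h)$. Hence $\Psi$ concentrates on a segment of the orbit of $\rho$, which is as short as we please. This gives (a).

Let $f_j=\tilde\chi\,y_j(t,x',\xi')$, where $\tilde\chi\in C_c^\infty$ equals one near the support of $\chi$ and near $\Phi_{[-3\ell,3\ell]}(\rho)$. Then $\Op(f_j)\Op(\chi)^*=\Op(\chi)^*y_j^w+O(h)$, which gives (b).

Finally, the $y_j(t)$ are invariant under the flow of $\xi_1-a$, and so under $H_p$ on $\Sigma$. The set $\{y_1=\dots=y_d=0\}$ consists locally of the points $(\partial_\eta\phi(x_0,\eta),\eta)$, and the flow carries these to the fibre over $x_0$. Passing to the limit gives (c).
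\end{proof}

\begin{prop}\label{dichotomy}
Let $u$ be a narrow quasimode satisfying \eqref{level}, and let $\gamma$ be the orbit of the point $\rho$ given by Lemma \ref{tube}. Then $\gamma$ is closed, and some defect measure of $u$ gives it positive mass. If $\theta^2/h$ is bounded, $\gamma$ is stable. If $\theta^2/h\to\infty$, $\gamma$ is refocusing.
\end{prop}

\begin{proof}
Let $f\in C_c^\infty$ take values in $[0,1]$ and equal one near $\Gamma$. By Lemma \ref{tube}(a), $\liminf\norm{\Op(f)u}\geq c>0$, with $c$ independent of $f$. This proves the statement about defect measures.

We may replace $P$ by a bounded self-adjoint operator with compactly supported symbol, agreeing with $P$ microlocally near $\Sigma$ and on the microsupport of $u$. Put $S_t=e^{-itP/h}$. For fixed $t$ we have $S_tu=e^{-it\nu}u+o(1)$, because $u$ is narrow. Hence $|\ip u{S_t\Psi}|\geq c/2$ for small $h$.

Given $L>2\ell$, apply Lemma \ref{bessel} to the vectors $S_{jL}\Psi$. Along a subsequence we obtain a fixed $t\geq L$ with
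\begin{equation}\label{overlap}
|\ip{\Psi}{S_t\Psi}|\geq c^2/8.
\end{equation}
The two vectors concentrate on $\Gamma$ and $\Phi_t(\Gamma)$ respectively, so these sets meet. Thus $\gamma$ is closed, and it has a period $T$ with $|T-t|\leq2\ell$. Write $\cP=\cP_{\rho,T}$.

Put $g_k=f_k\circ\Phi_{-t}$ and $g_k^0=f_k^0\circ\Phi_{-t}$. By Egorov's theorem,
$$\norm{\Op(g_k)S_t\Psi}\leq\norm{\Op(f_k)\Psi}+O_t(h)\leq Cm_k$$
for small $h$. The constant $C$ is independent of $t$, because $h=o(m_k)$.

By Lemma \ref{tube}(c), $H_pf_j^0=H_pg_k^0=0$ on $\Sigma$ near $\Gamma$. The Hamilton fields of $f_j^0$ and $g_k^0$ are therefore tangent to $\Sigma$ there, and their Poisson bracket can be computed in the quotient spaces $N_{\Phi_s\rho}$. For $|s|\leq\ell$, identify $N_{\Phi_s\rho}$ with $N_\rho$ by $d\Phi_s$. Then $df_j^0$ is independent of $s$. Since $|s+T-t|\leq3\ell$, we also have $dg_k^0=df_k^0\circ\cP^{-1}$. So on $\Gamma$ the bracket $\{f_j^0,g_k^0\}$ equals the constant
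$$\beta_{jk}=df_k^0\big(\cP^{-1}e_j\big),$$
where $e_j\in N_\rho$ is the class of $H_{f_j^0}$. The $e_j$ form a basis of $N_\rho$, and $e_1,\dots,e_d$ span $W$.

Apply Lemma \ref{uncertainty} with $A=\Op(f_j)$, $B=\Op(g_k)$, $\Psi'=S_t\Psi$ and $\beta=-\beta_{jk}$. The error $\varepsilon$ tends to zero because $\Psi$ concentrates on $\Gamma$. The constant $K$ depends on $t$ but not on $h$, and $h/m_k\to0$. Using \eqref{overlap} we conclude that
\begin{equation}\label{entries}
|\beta_{jk}|\leq C\limsup_{h\to0}\frac{m_jm_k}{h},
\end{equation}
with $C$ independent of $L$. As $L$ is arbitrary, \eqref{entries} holds for an unbounded set of periods $T$.

We use the following consequence of the Jordan form. If $\norm{A^k}+\norm{A^{-k}}$ is bounded along a sequence $k\to\infty$, then the matrix $A$ is power bounded.

Suppose that $\theta^2/h$ is bounded. Then \eqref{entries} bounds $\cP^{-1}$. It also bounds $\cP$, since $\cP$ is symplectic. Hence $\gamma$ is stable.

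Suppose that $\theta^2/h\to\infty$. For $j,k\leq d$, \eqref{entries} gives $\beta_{jk}=0$, so $\cP W=W$. For $j\leq d<k$ it bounds the restriction of $\cP^{-1}$ to $W$. For $k\leq d<j$ it bounds the action of $\cP^{-1}$ on $N_\rho/W\cong W^*$, and this action is the transpose of $\cP|_W$. The periods $T$ for which $\cP_{\rho,T}$ preserves $W$ form a group $T_0\Z$. It follows that $\cP_{\rho,T_0}|_W$ is power bounded. Transporting $W$ back to $V_{\rho'}$ shows that $\gamma$ is refocusing.
\end{proof}

\section{Approximate Solutions along Closed Orbits}\label{beams}

Let $\gamma(s)=\Phi_s(\rho)$ be an orbit with period $T$. By (A1), $\pi\gamma$ is an immersed curve. After doubling $T$ if necessary, there is a local diffeomorphism
$$\iota:(\R/T\Z)\times\{z\in\R^d:|z|<\varepsilon_0\}\to M,\qquad\iota(s,0)=\pi\gamma(s),$$
under which the density pulls back to $ds\,dz$ along $z=0$. We write $\iota_*$ for summation over preimages, also for functions of $s\in\R$. The section $s=\text{const}$ identifies $N_{\gamma(s)}$ with $\R^{2d}_{z,\zeta}$, and $V_{\gamma(s)}$ with $\{z=0\}$.

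We recall the first order Gaussian beam construction \cite{ralston,ralston82}. Let $Z_0$ be a complex symmetric matrix with $\Imag Z_0>0$. Let $Z(s)$ be the matrix whose graph $\{\zeta=Z(s)z\}$ is the image of the graph of $Z_0$ under $d\Phi_s$. Then $Z(s)$ is symmetric and $\Imag Z(s)>0$. Let $\zeta(s)$ be the momentum dual to $z$ along $\gamma$, let $\phi_0(s)=\int_0^s\xi\cdot\dot x$, and let $\chi_0$ be a cutoff equal to one near $z=0$. There is a non-vanishing function $a_0(s)$, independent of $h$, such that
$$v(s,z)=h^{-d/4}a_0(s)\chi_0(z)\exp\Big(\frac ih\big(\phi_0(s)+\zeta(s)\cdot z+\tfrac12Z(s)z\cdot z\big)\Big)$$
satisfies
\begin{equation}\label{beam}
P\iota_*(\omega v)=\tfrac hi\,\iota_*(\omega'v)+O_{L^2}(h^{3/2})\qquad\text{for all }\omega\in C_c^\infty(\R).
\end{equation}
The construction applies to pseudodifferential $P$. Indeed, each linear factor vanishing on $\gamma$ acts on $v$ as $O(h^{1/2})$, so only finite Taylor polynomials of the symbol along $\gamma$ enter \eqref{beam}.

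For two such beams, $\ip{v_1(s)}{v_2(s)}_{L^2_z}$ is independent of $h$ up to $O(h^\infty)$. By \eqref{beam} and the self-adjointness of $P$, its limit integrates to zero against $\omega'$ for every $\omega$ of small support. The limit is thus independent of $s$. In particular,
\begin{equation}\label{flux}
\text{the $L^2_z$ norm of a linear combination of beams is constant in $s$, up to $o(1)$.}
\end{equation}
We normalise so that $\norm{v(s)}_{L^2_z}=1+o(1)$. Note that $v(s+T,z)$ is itself a beam, up to a unimodular factor, with $Z_0$ replaced by $Z(T)$.

\begin{prop}\label{construction}
If $\gamma$ is refocusing, then $q_c$ is attained. If $\gamma$ is stable, then every $q\in[2,q_c]$ is attained, and every $q\in[2,\frac{2n}{n-1}]$ is attained on any compact hypersurface $Y$ containing an arc of $\pi\gamma$.
\end{prop}

\begin{proof}
Let $\mathcal X$ be the space $L^q(M)$ or $L^q(Y)$ in question, and let $\delta$ be its exponent. We first find beams, depending on a large parameter $K$, such that for some real $\alpha=\alpha(h,K)$,
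\begin{equation}\label{almost}
\norm{v(s+T)-e^{i\alpha}v(s)}_{L^2_z}\lesssim K^{-2}+o(1),\qquad\norm{\iota_*(\omega v)}_{\mathcal X}\gtrsim h^{-\delta}.
\end{equation}
Here $s$ is bounded, and $\omega$ is a fixed cutoff with small support that equals one near $s=0$. All implied constants are independent of $K$ once $h\leq h(K)$.

Suppose that $\gamma$ is stable. The powers of $\cP_{\rho,T}$ have compact closure in the symplectic group, so they fix a point $Z_0$ of the Siegel half space. For this $Z_0$ we have $Z(T)=Z_0$, and the first part of \eqref{almost} follows from \eqref{flux}. The second part follows by integrating a Gaussian of height $h^{-d/4}$ and width $h^{1/2}$. In the hypersurface case we place $s=0$ inside the given arc.

Suppose that $\gamma$ is refocusing at $\rho$. After a linear change of $z$,
$$\cP_{\rho,T}(z,\zeta)=(Oz,\,O\zeta+Cz)$$
with $O$ orthogonal. Take $Z_0=iK^2I$. Then
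$$Z(T)=iK^2I+CO^T,$$
and $CO^T$ is real and independent of $K$. So $v(T,z)$ is a unimodular multiple of $v(0,z)e^{iCO^Tz\cdot z/2h}$. Since $v(0,\cdot)$ has width $h^{1/2}/K$, we get $\norm{v(T)-e^{i\alpha}v(0)}\lesssim K^{-2}+o(1)$. By \eqref{flux} this persists for bounded $s$.

For the lower bound, write the $z$ component of $d\Phi_s(z,\zeta)$ as $A_sz+B_s\zeta$, so that $A_s=I+O(s)$ and $B_s=O(s)$. Then
$$\Imag Z(s)=\big((A_s+B_sZ_0)^{-1}\big)^*(\Imag Z_0)(A_s+B_sZ_0)^{-1}.$$
This is comparable to $K^2I$ for $|s|\leq cK^{-2}$. Therefore
$$\norm{\iota_*(\omega v)}_{L^{q_c}}^{q_c}\gtrsim K^{-2}(K^2/h)^{d(q_c-2)/4}=h^{-1},$$
which completes the proof of \eqref{almost}.

We now close up the beam. Choose $\nu_0\in[0,2\pi/T)$ with $e^{i(\nu_0T+\alpha)}=1$. Choose $0\leq\varrho\in C_c^\infty(\R)$ with $\sum_j\varrho(s+jT)=1$ and $\varrho=1$ on the support of $\omega$. Define a $T$-periodic function $\tilde v$ and functions $u_l$ on $M$ by
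$$\tilde v(s,z)=\sum_{j\in\Z}\varrho(s+jT)e^{i\nu_0(s+jT)}v(s+jT,z),\qquad u_l=\iota_*\big(e^{2\pi ils/T}\tilde v\big),$$
where the last sum is over preimages with $s\in\R/T\Z$. Put $\nu_l=\nu_0+2\pi l/T$. Since $\sum_j\varrho'(s+jT)=0$, \eqref{beam} and \eqref{almost} give, for fixed $l$,
\begin{equation}\label{narrow}
\norm{u_l}\lesssim1,\qquad\norm{(P-h\nu_l)u_l}\lesssim h\big(K^{-2}+o(1)\big).
\end{equation}

Different branches of the beam might cancel in $u_l$, so we must choose $l$. Cut $\tilde v$ by a fixed partition of unity in $s$ into pieces on which $\iota$ is injective. By \eqref{beam} and Theorem \ref{known}, each piece is $O(h^{-\delta})$ in $\mathcal X$. Hence
$$\norm{\iota_*(m\tilde v)}_{\mathcal X}\lesssim\norm m_{L^\infty}h^{-\delta}$$
for every bounded periodic function $m(s)$. Approximate $\omega$ uniformly by a trigonometric polynomial independent of $K$ and $h$. By \eqref{almost}, a fixed finite linear combination of the $u_l$ then has norm $\gtrsim h^{-\delta}$ in $\mathcal X$. So $\norm{u_l}_{\mathcal X}\gtrsim h^{-\delta}$ for some bounded $l$.

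Finally let $K\to\infty$ sufficiently slowly as $h\to0$. The resulting family is localised, and \eqref{narrow} gives $(P-h\nu_l)u_l=o(h)$. By Theorem \ref{known} and the lower bound in $\mathcal X$, we have $\norm{u_l}\gtrsim1$. Its normalisation is the required narrow quasimode.
\end{proof}

\section{Completion of Proof}\label{completion}

We use the following observation twice. Let $q_1<q<q_2$, and suppose that
\begin{equation}\label{three}
\int|u|^{q_i}\lesssim\alpha^{q_i}m\quad(i=1,2),\qquad\int|u|^q\gtrsim\alpha^qm.
\end{equation}
For small $c$, the regions $\{|u|<c\alpha\}$ and $\{|u|>\alpha/c\}$ contribute less than half of the last integral. Hence $|u|\geq c\alpha$ on a set of measure $\gtrsim m$.

\begin{proof}[Proof of Theorem \ref{main}]
If $u$ saturates the $L^\infty$ estimate, then by \eqref{sobolev} it saturates the $L^q$ estimate for every $q\geq q_c$. If $u$ saturates the estimate for some $q>q_c$, then H\"older's inequality between $L^{q_c}$ and $L^\infty$ shows that it saturates the $L^\infty$ estimate. This proves (iii). Together with Proposition \ref{construction}, it also proves sufficiency in (i) and (ii).

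Let $u$ be a narrow quasimode that saturates the estimate for some $2<q<q_c$. Then \eqref{three} holds with $q_1=2$, $q_2=q_c$, $\alpha=h^{-d/4}$ and $m=h^{d/2}$. This gives \eqref{level} with $\theta=h^{1/2}$, and Proposition \ref{dichotomy} yields a stable closed orbit.

Now let $u$ saturate the estimate at $q_c$. We have
$$\norm u_{L^{q_c}}^{q_c}\lesssim\norm u_{L^{q_c,\infty}}^{q_c-2}\norm u_{L^{q_c,2}}^2,$$
so Lemma \ref{lorentz} gives $\norm u_{L^{q_c,\infty}}\gtrsim h^{-1/q_c}$. Thus there is a height, which we write as $(\theta/h)^{d/2}$, such that
$$\big|\{|u|>(\theta/h)^{d/2}\}\big|\gtrsim h^{-1}(h/\theta)^{d+2}=h^n\theta^{-d-2}.$$
Since $\norm u=1$, we must have $\theta\gtrsim h^{1/2}$. If $\theta\gtrsim1$ along a subsequence, then $u$ saturates the $L^\infty$ estimate along it. Otherwise \eqref{level} holds. We pass to a subsequence along which $\theta^2/h$ is bounded or tends to infinity, and apply Proposition \ref{dichotomy}.
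\end{proof}

For Theorem \ref{restriction} we need to move a level set from $Y$ into $M$. Let $(y,z)$ be Fermi coordinates near a point of $Y$, so that $z$ is the signed distance to $Y$. If $Y$ is an arc, we extend it slightly.

\begin{lem}\label{thicken}
Let $Y$ be totally geodesic and let $u$ be a narrow quasimode of $h^2\Delta_g-1$. Let $\chi(y)$ be a smooth cutoff supported in the chart. For every $\varepsilon>0$ there is $\ell>0$ such that, for small $h$,
$$\norm{\chi\,\big(u(\cdot,z)-u(\cdot,0)\big)}_{L^2_y}\leq\varepsilon h^{-1/4}\qquad\text{whenever }|z|\leq\ell h^{1/2}.$$
\end{lem}

\begin{proof}
Embed a neighbourhood in $Y$ of the support of $\chi$ isometrically in a closed manifold $Y'$ of the same dimension. The second fundamental form of $Y$ vanishes, so
$$h^2\Delta_g=h^2D_z^2+h^2\Delta_{Y'}+z^2A_1+hA_2,$$
where the $A_i$ are semiclassical differential operators. Put $v(Z)=h^{1/4}\chi\,u(\cdot,h^{1/2}Z)$. Fix $L\geq2$ and take norms in $L^2(Y'\times[-L,L])$. Since $u$ is localised, for small $h$ we have
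$$v''+h^{-1}(1-h^2\Delta_{Y'})v=f,\qquad\norm v\lesssim1,\qquad\norm f\lesssim L^2.$$

Expanding in eigenfunctions of $\Delta_{Y'}$ gives scalar equations $v_k''+\mu_kv_k=f_k$ on $[-L,L]$. Let $\mu\geq1$. If $|\mu_k|\geq\mu$, then
$$\sup_{|Z|\leq1}|v_k|^2\lesssim L^{-1}\norm{v_k}^2+L\mu^{-1}\norm{f_k}^2.$$
To see this, note that there is a particular solution bounded by $C(L/\mu)^{1/2}\norm{f_k}$ on $[-L,L]$. It is given by Duhamel's formula when $\mu_k>0$, and by the decaying Green function when $\mu_k<0$. Every homogeneous solution $v_0$ satisfies $\sup_{|Z|\leq1}|v_0|^2\lesssim L^{-1}\norm{v_0}^2$, and the bound follows.

If $|\mu_k|<\mu$, then Sobolev embedding gives $\sup_{|Z|\leq1}|v_k'|\lesssim\mu\norm{v_k}+\norm{f_k}$. Summing over $k$, we find for $|Z|\leq1$ that
$$\norm{v(Z)-v(0)}^2_{L^2(Y')}\lesssim L^{-1}+L^5\mu^{-1}+Z^2(\mu^2+L^4).$$
Choose $L$ large, then $\mu$ large, and then $\ell$ small.
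\end{proof}

\begin{proof}[Proof of Theorem \ref{restriction}]
Sufficiency is contained in Proposition \ref{construction}. For necessity we may assume $q>2$. Indeed, if $n=2$ then $\delta_Y(2)=\delta_Y(3)$, so saturation at $q=2$ implies saturation at $q=3$.

By Theorem \ref{known}, \eqref{three} holds on $Y$ with $q_1=2$, $q_2=\frac{2n}{n-1}$, $\alpha=h^{-d/4}$ and $m=h^{(d-1)/2}$. So $|u|\geq c\alpha$ on a subset of $Y$ of measure $\gtrsim h^{(d-1)/2}$. We may take this subset to lie in one chart, in the region where $\chi=1$.

Apply Lemma \ref{thicken}. For each $|z|\leq\ell h^{1/2}$, the inequality $|u(y,z)|\geq c\alpha/2$ fails on a part of this subset of measure at most $C\varepsilon^2h^{(d-1)/2}$. For small $\varepsilon$ we obtain \eqref{level} with $\theta=h^{1/2}$, and with $E_h$ inside an $O(h^{1/2})$ neighbourhood of $Y$.

By Proposition \ref{dichotomy} and Lemma \ref{tube}(d), some stable closed geodesic lies in $Y$ for a set of times of positive measure. At a point of density of this set it is tangent to $Y$. Since $Y$ is totally geodesic, the geodesic has an arc in $Y$.
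\end{proof}

\begin{proof}[Proof of Corollary \ref{laplace}]
If $\Lambda(q)>0$, a diagonal choice of spectral clusters gives a saturating narrow quasimode. Conversely, let $u$ be such a quasimode, and put $\lambda=h^{-1}(1+h\nu)^{1/2}$. For fixed $\varepsilon$, let $u'$ be the part of $u$ with frequencies outside $[\lambda-\varepsilon/2,\lambda+\varepsilon/2]$. Then $u'$ is localised, $\norm{u'}=o(1)$ and $\norm{Pu'}=o(h)$. By Theorem \ref{known} it is $o(h^{-\delta(q)})$ in $L^q$. Hence $\Lambda(q)>0$.

(a) On a surface the Poincar\'e map $\cP$ lies in $SL_2(\R)$. A hyperbolic geodesic is neither stable nor refocusing. A geodesic with $|\operatorname{tr}\cP|<2$ or $\cP=\pm I$ is stable. It also has conjugate points, since otherwise $\cP$ would preserve a line (the Green bundle) in the first case, while in the second every Jacobi field is periodic up to sign. In the remaining, parabolic, case there is a non-zero Jacobi field that is periodic up to sign. It spans the only line invariant under any non-zero power of $\cP$. The geodesic is therefore refocusing exactly when this field has a zero. By Sturm's separation theorem, that happens exactly when there are conjugate points. Now apply Theorem \ref{main}(ii).

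(b) On $(\R/2\pi\Z)^2$ take the metric
$$dr^2+c^2f(r)^2d\varphi^2,\qquad f(r)=2+\cos r-\tfrac13\cos^3r,$$
for which $f'=-\sin^3r$. The only geodesic parallels are $r=0$ and $r=\pi$. The curvature vanishes along both, so their Jacobi fields grow linearly and they are not stable.

Every other closed geodesic satisfies $\dot r^2=1-I^2/f^2$ and $\dot\varphi=I/(cf^2)$ for a constant $I$, where either $|I|<\min f$ or $\min f<|I|<\max f$. During one period of $r$, the angle $\varphi$ advances by $\Theta(I)/c$, where
$$\Theta(I)=\oint If^{-2}\big(1-I^2/f^2\big)^{-1/2}|dr|$$
is analytic on each of these ranges. The geodesic is closed when $\Theta(I)\in2\pi c\,\mathbb Q$. Its Poincar\'e map is then a shear, which is power bounded only if $\Theta'(I)=0$.

In the first range $\Theta'>0$. In the second range $\Theta\neq0$, and $\Theta$ has at most countably many critical values. We may therefore choose $c$ so that no closed geodesic is stable. Then $\Lambda(q)=0$ for $2<q<6$.

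In the second range $\Theta$ is unbounded, as the period of $r$ diverges when $|I|\to\min f$. So closed geodesics occur in this range. The normal component of $\partial_\varphi$ along such a geodesic is a non-zero periodic Jacobi field, and it vanishes wherever $\dot r=0$. The geodesic is thus refocusing, and $\Lambda(6)>0$.

Finally, no point is self-focal. If all geodesics from a point returned to it at a common time, their lifts to $\R^2$ would by continuity end at one point. This fails for the two meridian directions. By \cite{sz16} we have $\Lambda(\infty)=0$, and Theorem \ref{main}(iii) gives $\Lambda(q)=0$ for all $q>6$.
\end{proof}

\end{document}
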